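\documentclass[12pt]{amsart}

\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[hidelinks]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\adj}{adj}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fq}{\mathfrak q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\FF}{\mathbb F}
\newcommand{\PP}{\mathbb P}

\begin{document}

\title{A singly exponential bound in Greenberg's approximation theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the constants in Greenberg's approximation theorem are singly exponential in the number of variables. Consider equations of degree at most $d$ in $n$ variables over a perfect field $k$, and put $N=2^{n+1}(n!)^{2n}d^nr$. Then every solution in $k[[t]]$ modulo $t^{N+1}$ agrees modulo $t^{r+1}$ with an exact solution. The factor $d^n$ is optimal. For integer coefficients, a singly exponential $p$-adic precision decides solvability in $\ZZ_p$. We also decide solvability over a finite field $\FF_q$ in expected time singly exponential in $n$ and polynomial in $\log q$. The proofs combine a Frobenius presentation, which produces smooth subvarieties with equations of degree linear in $d$, with a descent through Chow forms.
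\end{abstract}

\maketitle

\section{Introduction}

Greenberg \cite{Gre} proved that, over a complete discrete valuation ring, a sufficiently accurate approximate solution of a polynomial system lies near an exact solution. The accuracy needed grows linearly with the nearness required. Birch and McCann \cite{BM} gave a computable criterion over $\ZZ_p$. To our knowledge, all earlier general estimates for the constants are at least doubly exponential in the number of variables. We show that one exponential suffices.

Let $R=k[x_1,\ldots,x_n]$, where $k$ is a perfect field and $n\ge1$. Let $I=(f_1,\ldots,f_s)$ be a nonzero ideal with $\deg f_j\le d$, where $d\ge1$, and let $V\subset\mathbb A^n_k$ be its zero set. Throughout, we put
\[
D=(n!)^2d.
\]
The valuation of a tuple is the least valuation of an entry. For an integer $r\ge0$, the \emph{Greenberg function} $\beta_I(r)$ is the least integer $N\ge0$ with the following property: if $\gamma\in k[[t]]^n$ and $\ord f_j(\gamma)>N$ for all $j$, then $I$ has a zero $\gamma^*\in k[[t]]^n$ with $\ord(\gamma^*-\gamma)>r$.

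Hickel \cite{Hic} bounded the Greenberg function of a hypersurface by means of its Jacobian ideal. For arbitrary systems, Rond \cite{Ron} bounded the slope of $\beta_I$ by a polynomial in $d$ whose degree is exponential in $n$. Our first result determines the correct degree.

\begin{theorem}\label{thm:main}
Over every perfect field, and for every $r\ge0$,
\[
\beta_I(r)\le 2(2D)^n\,r=2^{n+1}(n!)^{2n}d^n\,r.
\]
For all $n$ and $d$, there is an ideal $I$ as above with $\beta_I(r)\ge d^nr$ for every $r$.
\end{theorem}

Equations that involve $t$ cost one more variable.

\begin{corollary}\label{cor:t}
Let $f_1,\ldots,f_s\in k[t,x_1,\ldots,x_n]$ have total degree at most $d$, and let $r\ge1$. If $\gamma\in k[[t]]^n$ satisfies
\[
\ord f_j(t,\gamma)>2^{n+2}((n+1)!)^{2n+2}d^{n+1}r\quad\text{for all }j,
\]
then the system has a solution $\gamma^*\in k[[t]]^n$ with $\ord(\gamma^*-\gamma)>r$.
\end{corollary}

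Now suppose that the $f_j$ have integer coefficients of absolute value at most $H$, where $H\ge2$. Improving on \cite{BM}, Chistov \cite{Chi22} constructed a positive integer $A$ with
\[
\log A\le (nd)^{O(2^nn^3)}\log H
\]
such that, for every prime $p$, solvability in $\ZZ_p$ is equivalent to solvability modulo $p^{v_p(A)+1}$. We remove the factor $2^n$ from the exponent. Constants implied by $O(\cdot)$ are absolute.

\begin{theorem}\label{thm:padic}
There is a positive integer $A$, depending on the $f_j$, with
\[
\log A\le(2D)^{O(n^2)}\log H\le(2nd)^{O(n^3)}\log H
\]
and the following property. Let $p$ be a prime and $r\ge0$ an integer. If $\gamma\in\ZZ_p^n$ satisfies
\[
v_p(f_j(\gamma))>2(2D)^nr+v_p(A)\quad\text{for all }j,
\]
then the system has a solution $\gamma^*\in\ZZ_p^n$ with $v_p(\gamma^*-\gamma)>r$.
\end{theorem}

The case $r=0$ is the criterion above. It places solvability in $\ZZ_p$ in nondeterministic exponential time, since one can guess a solution to the required precision. One exponential is necessary. If $H$ is a power of $2$, the polynomials $x_1-H$, $x_{i+1}-x_i^d$ $(1\le i<n)$ and $x_n^d$ force $\log A\ge d^n\log H$. The theorem applies to $\QQ_p$-points of projective varieties, by using the standard charts. It does not bound the smallest $\QQ_p$-point of an affine variety.

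Over finite fields, Huang and Wong \cite{HW} decided solvability modulo a large prime $p$ in randomized time $d^{n^{O(n)}}(s\log p)^{O(1)}$. Kayal \cite{Kay} gave a deterministic polynomial time algorithm for fixed $n$. Our construction removes the double exponential here as well.

\begin{theorem}\label{thm:finite}
Let $k=\FF_q$. There is a Las Vegas algorithm that decides whether $V(\FF_q)$ is empty in expected time
\[
(2D)^{O(n^3)}(s\log q)^{O(1)}\le(2nd)^{O(n^4)}(s\log q)^{O(1)}.
\]
\end{theorem}

The classical arguments pass to a radical, then to a singular locus, and repeat. Each repetition raises the degree bound to a power. The next theorem lets us use the same bound $D$ at every stage. For an ideal $\fa$, write $\fa_{\le e}$ for the vector space of its elements of degree at most $e$.

\begin{theorem}\label{thm:envelope}
Let $\fp\supseteq I$ be a prime ideal. There are integers $c,e\ge1$ with $ce\le D$, and a prime $\fq$ of height $c$, such that
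\[
I+(\fp_{\le e})\subseteq\fq\subseteq\fp
\]
and the Jacobian matrix of a basis of $\fp_{\le e}$ has rank $c$ modulo $\fp$.
\end{theorem}

Thus every subvariety of $V$ lies in a subvariety of $V$ that is smooth at its generic point and is cut out there by equations of degree at most $D$. It follows that $V$ is a union of at most $nD^n$ smooth pieces (Corollary~\ref{cor:cover}). In characteristic zero, Chistov \cite{Chi03} obtained smooth covers with $C(n)d^n$ pieces, where $C(n)$ is doubly exponential.

The main idea comes from the work of Trung and Zhu \cite{TZ} on the regularity of normalizations. They choose a power $q$ of the characteristic so large that a fixed auxiliary element becomes negligible. They then expand over the subring of $q$th powers, obtain a presentation whose degrees do not depend on $q$, and reach characteristic zero by specialization. We apply these steps to a minimal prime in place of a normalization.

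Several other ingredients have earlier sources. The degree estimate for Frobenius coefficients appears in Blickle, Musta\c t\u a and Smith \cite{BMS}, and the element $F$ of Lemma~\ref{lem:frobenius} is of the kind used by Fedder \cite{Fed}. In characteristic zero, Proposition~\ref{prop:parameters} can also be deduced from vanishing theorems, by the method of Esnault and Viehweg \cite{EV}; see \cite[Chapters 9 and 10]{Laz}. Related interpolation bounds are due to Chardin and Philippon \cite{CP}. The descent through Chow forms follows Nesterenko \cite{Nes} and Philippon \cite{Phi}. We use no resolution of singularities, whose effective versions in \cite{BGMW11,BGMW25} apply to much more than is needed here.

Section~\ref{sec:frobenius} constructs the Frobenius presentation and proves Theorem~\ref{thm:envelope}. Section~\ref{sec:lifting} develops the descent and the height estimates, and ends with the proofs of the remaining results.

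\section{Frobenius presentations and smooth envelopes}
\label{sec:frobenius}

In this section, we find local parameters of small degree at a minimal prime, and then at an arbitrary prime containing $I$.

We use the Jacobian criterion over a perfect field in the following form. If $\fq$ is a prime of height $c$, the Jacobian matrix of a set of elements of $\fq$ has rank at most $c$ modulo $\fq$. Equality holds exactly when these elements generate $\fq R_\fq$.

Suppose that $\operatorname{char}k=p>0$, and let $q$ be a power of $p$. Every $F\in R$ has a unique expansion
\[
F=\sum_{0\le\alpha_1,\ldots,\alpha_n<q}F_\alpha^q\,x^\alpha,
\qquad F_\alpha\in R,\qquad q\deg F_\alpha\le\deg F.
\]
For an ideal $J$, let $J^{[q]}$ be the ideal generated by the $q$th powers of its elements. Then
\begin{equation}\label{eq:coefficients}
F\in J^{[q]}\iff F_\alpha\in J\text{ for all }\alpha,
\qquad (y^qF)_\alpha=yF_\alpha .
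\end{equation}

The next lemma treats several primes at once, because a prime can split under reduction to positive characteristic.

\begin{lemma}[A Frobenius presentation]\label{lem:frobenius}
Suppose that $\operatorname{char}k>0$. Let $\fa$ be the intersection of a nonempty set of minimal primes $\fp_1,\ldots,\fp_l$ of $I$, all of height $c$. Then there is $u\notin\fa$ with $u\fa\subseteq(\fa_{\le cd})$.
\end{lemma}

\begin{proof}
We begin with two consequences of \eqref{eq:coefficients}. First, suppose that $w$ lies in no $\fp_i$ and that $wF\in\fa^{[q]}$. Then $w^qF\in\fa^{[q]}$, so $wF_\alpha\in\fa$ for all $\alpha$. Hence $F\in\fa^{[q]}$.

Second, $\fa^{[q]}=\bigcap_i\fp_i^{[q]}$. The ideal $\fp_iR_{\fp_i}$ has $c$ generators, so $\fp_i^{c(q-1)+1}\subseteq\fp_i^{[q]}$ after localizing at $\fp_i$. The first observation, applied to $\fp_i$, gives the same inclusion in $R$. Therefore
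\begin{equation}\label{eq:pigeonhole}
I^{c(q-1)+1}\subseteq\fa^{[q]}.
\end{equation}

Choose generators $y_j$ of $\fa$, of degree at most $b$. Since the $\fp_i$ are minimal over $I$, there are $\mu\ge1$ and $w\notin\bigcup_i\fp_i$ with $w\fa^\mu\subseteq I$. These data do not depend on $q$. Now fix $q>\mu b$.

Among the products of the $f_j$ that lie outside $\fa^{[q]}$, choose a product $f$ with the largest number of factors. The empty product is allowed. By \eqref{eq:pigeonhole}, $\deg f\le c(q-1)d$. Maximality gives $fI\subseteq\fa^{[q]}$, and the first observation then gives $f\fa^\mu\subseteq\fa^{[q]}$.

Multiply $f$ by a longest possible product of the $y_j$ such that the result $F$ remains outside $\fa^{[q]}$. Fewer than $\mu$ factors are used. Hence, for every $j$,
\[
y_jF\in\fa^{[q]},\qquad
\deg(y_jF)\le c(q-1)d+\mu b<(cd+1)q.
\]
All coefficients $(y_jF)_\alpha$ therefore belong to $\fa_{\le cd}$.

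Put $J=(\fa_{\le cd})$. By \eqref{eq:coefficients}, $y_jF\in J^{[q]}$. Thus $y_j^qF\in J^{[q]}$, and so $y_jF_\alpha\in J$ for all $j$ and $\alpha$. Since $F\notin\fa^{[q]}$, some $F_\alpha$ lies outside $\fa$. Take $u=F_\alpha$.
\end{proof}

\begin{proposition}\label{prop:parameters}
Let $k$ be any perfect field, and let $\fq$ be a minimal prime of $I$ of height $c$. Then the Jacobian matrix of a basis of $\fq_{\le cd}$ has rank $c$ modulo $\fq$.
\end{proposition}

\begin{proof}
In positive characteristic, apply Lemma~\ref{lem:frobenius} to $\fa=\fq$ and use the Jacobian criterion.

Suppose that $\operatorname{char}k=0$. Take a monic Gr\"obner basis of $\fq$ for a monomial order that refines degree. Let $g_1,g_2,\ldots$ be the monomial multiples of its members that have degree at most $cd$. They span $\fq_{\le cd}$. Assume that all $c\times c$ minors of their Jacobian matrix lie in $\fq$. Choose $w\notin\fq$ and $\mu\ge1$ with $w\fq^\mu\subseteq I\subseteq\fq$.

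These polynomials, and the finitely many identities that express the stated inclusions, are defined over a finitely generated $\ZZ$-subalgebra $T\subset k$. The scheme $V(\fq)$ is geometrically reduced and has pure codimension $c$, and $w$ vanishes on none of its components. After localizing $T$, the same holds in every fiber \cite[\S9]{EGA}.

Reduce modulo a maximal ideal of $T$. The residue field is finite, hence perfect. By Buchberger's criterion, the monic basis remains a Gr\"obner basis of the ideal $\fa$ that it generates. Thus the reductions $\bar g_i$ span $\fa_{\le cd}$. The ideal $\fa$ is radical, and the inclusions $\bar w\fa^\mu\subseteq\bar I\subseteq\fa$ show that its minimal primes are minimal over $\bar I$.

By Lemma~\ref{lem:frobenius}, the $\bar g_i$ generate $\fa$ locally at one of these primes. Some $c\times c$ Jacobian minor of the $\bar g_i$ therefore lies outside $\fa$. This contradicts our assumption.
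\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:envelope}]
For $0\le j\le n$, put $D_j=(j!)^2d$ and $I_j=(\fp_{\le D_j})$. Then
\[
I\subseteq I_0\subseteq\cdots\subseteq I_n\subseteq\fp.
\]
Choose a minimal prime $\fq_n\subseteq\fp$ of $I_n$. Going downward, choose a minimal prime $\fq_j\subseteq\fq_{j+1}$ of $I_j$. These $n+1$ primes have heights between $1$ and $n$, so two consecutive ones agree.

Let $j$ be the largest index with $\fq_j=\fq_{j+1}$. Call this prime $\fq$, and let $c$ be its height. The chain $\fq_{j+1}\subsetneq\cdots\subsetneq\fq_n$ gives $c\le j+1$. Put $e=cD_j$. Then $ce\le D_{j+1}\le D$.

Since $I_{j+1}\subseteq\fq\subseteq\fp$, the primes $\fp$ and $\fq$ have the same elements of degree at most $D_{j+1}$. In particular, $\fp_{\le e}=\fq_{\le e}$. Apply Proposition~\ref{prop:parameters} to $I_j$ and $\fq$. It gives a $c\times c$ Jacobian minor $\Delta\notin\fq$ formed from elements of $\fp_{\le e}$. As $\deg\Delta\le ce\le D_{j+1}$, we have $\Delta\notin\fp$. The Jacobian rank modulo $\fp$ is thus at least $c$. It is at most the rank modulo $\fq$, which is $c$.
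\end{proof}

Let $Z\subseteq V$ be an integral closed subvariety. An \emph{envelope} of $Z$ consists of the following data:
\begin{itemize}
\item an integral closed subvariety $Y$ of codimension $c$ in $\mathbb A^n$, with $Z\subseteq Y\subseteq V$;
\item polynomials $g_1,\ldots,g_c$ of degree at most $D$ that vanish on $Y$;
\item a $c\times c$ Jacobian minor $\Delta$ of these polynomials, of degree at most $D$, that does not vanish on $Z$.
\end{itemize}
Theorem~\ref{thm:envelope} shows that an envelope exists. Moreover, the $g_i$ can be selected from any spanning set of $I(Z)_{\le e}$, for a suitable $e\le D$.

The scheme $\{g_1=\cdots=g_c=0,\ \Delta\ne0\}$ is smooth of pure codimension $c$, and $Y\setminus V(\Delta)$ is one of its connected components. By B\'ezout's inequality, $\deg Y\le D^n$.

\section{Chow forms and lifting}
\label{sec:lifting}

In this section, we cut affine space successively by hypersurfaces of degree at most $D$ and follow an approximate solution through the resulting varieties.

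\subsection{Chow forms}

Varieties are integral and defined over $k$. We regard $\mathbb A^n$ as the chart $x_0\ne0$ of $\PP^n$, and identify an affine variety with its closure.

Let $Z\subseteq\PP^n$ have dimension $m$ and degree $\sigma$. Its Chow form $F_Z(u_0,\ldots,u_m)$ is an irreducible polynomial in the coefficients $u_{ij}$ of $m+1$ linear forms $u_i$. It has degree $\sigma$ in each $u_i$ and is unique up to a scalar. Over $\bar k$, it is the product of the Chow forms of the geometric components. We use the following standard properties; see \cite{Phi,Nes} and \cite[Section~1]{DKS}.

\begin{enumerate}
\item[(C1)] Adding a multiple of $u_0$ to another $u_i$ does not change $F_Z$.
\item[(C2)] Let $\ell=(\ell_1,\ldots,\ell_m)$ be linear forms over an algebraically closed extension of $k$, with $F_Z(u_0,\ell)\ne0$. Then
\[
F_Z(u_0,\ell)=a\prod_{\nu=1}^{\sigma}u_0(z_\nu),
\]
where the vectors $z_\nu$ represent points of $Z$. For generic $\ell$, these points are distinct.
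\item[(C3)] Let $G$ be a form of degree $E$ over $k$ that does not vanish on $Z$. Write the intersection cycle as $Z\cdot G=\sum_W\iota_WW$. There is $b\in k^*$ such that, for every $\ell$ as in (C2),
\[
a^E\prod_\nu G(z_\nu)=b\prod_WF_W(\ell)^{\iota_W}.
\]
If $m\ge1$, then $\sum_W\iota_W\deg W=E\sigma$. If $m=0$, the product on the right is empty.
\end{enumerate}

The equations of $Z$ can be recovered from $F_Z$ by linear algebra.

\begin{lemma}\label{lem:gradient}
Suppose that $Z$ meets $\mathbb A^n$. Put $F=F_Z$ and fix $E\ge1$. For $g\in R$ of degree at most $E$, set
\[
G=x_0^Eg(x/x_0),\qquad
P_g=G\left(\frac{\partial F}{\partial u_{00}},\ldots,\frac{\partial F}{\partial u_{0n}}\right).
\]
Regard $F$ and $P_g$ as polynomials in $u_{00}$ over the field generated by the other variables. Then $F$ has degree $\sigma$, and $g$ vanishes on $Z$ if and only if $F$ divides $P_g$.

Let $\Lambda$ be the leading coefficient of $F$. If $g$ does not vanish on $Z$, then
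\begin{equation}\label{eq:resultant}
b\prod_WF_W(u_1,\ldots,u_m)^{\iota_W}
=\Lambda^E\,\frac{\Res(F,P_g)}{\Res(F,P_1)},
\end{equation}
where $P_g$ and $P_1$ are given the same formal degree.
\end{lemma}

\begin{proof}
Apply (C2) with $\ell=(u_1,\ldots,u_m)$. By (C3), a form that does not vanish on $Z$ vanishes at no $z_\nu$. We may therefore scale each $z_\nu$ to have zeroth coordinate $1$. Then $a=\Lambda$, and $F$ has $\sigma$ distinct roots in $u_{00}$.

At the $\nu$th root, the gradient of $F$ with respect to $u_0$ equals $z_\nu$ times the nonzero value of $\partial F/\partial u_{00}$. Hence $P_g/P_1$ takes the value $G(z_\nu)$ there. This proves the divisibility criterion. Taking the product over the roots and using (C3) gives \eqref{eq:resultant}.
\end{proof}

\subsection{A tree of hypersurface sections}

We construct a finite rooted tree of varieties, with root $\PP^n$. For each node $Z$, we choose a polynomial $h_Z$ of degree at most $D$ that does not vanish on $Z$.

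If $Z\not\subseteq V$, let $h_Z$ be one of the $f_j$ that does not vanish on $Z$. If $Z\subseteq V$, choose an envelope $Y_Z$ of $Z$, and let $h_Z$ be its minor $\Delta$.

Put $G_Z=x_0^Dh_Z(x/x_0)$. The children of $Z$ are the components of $Z\cdot G_Z$ that meet $\mathbb A^n$. Let $b_Z$ be the constant of (C3) for $Z$ and $G_Z$. By (C3), the degrees of the nodes of codimension $j$ have sum at most $D^j$. In particular,
\begin{equation}\label{eq:degree}
\deg Z\le D^{\,n-\dim Z}
\end{equation}
for every node, and there are at most $nD^n$ nodes besides the root.

\begin{corollary}\label{cor:cover}
The set $V$ is the union of the smooth varieties $Y_Z\setminus V(h_Z)$, where $Z$ runs over the nodes contained in $V$. There are at most $nD^n$ of them.
\end{corollary}

\begin{proof}
Given $x\in V$, choose a node $Z$ of least dimension containing $x$. Then $h_Z(x)\ne0$, since otherwise $x$ would lie in a child of $Z$. Thus $h_Z$ is not one of the $f_j$. It follows that $Z\subseteq V$ and $x\in Y_Z\setminus V(h_Z)$.
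\end{proof}

\subsection{Proximity and lifting}

Let $K\supseteq k$ be a complete discretely valued field, with valuation $v$ and valuation ring $O$. Assume that the $f_j$ and the equations $g_i$ of all the chosen envelopes have coefficients in $O$. We extend $v$ to polynomials by the Gauss valuation, and scale all Chow forms so that $v(F_Z)=0$.

Fix $\gamma\in O^n$. For independent variables $\tau_{ij}$, put
\[
\ell_i=\sum_{j=1}^n\tau_{ij}(x_j-\gamma_jx_0)\qquad(0\le i\le n).
\]
These are generic linear forms vanishing at $(1,\gamma)$. For a variety $Z\subseteq\PP^n$ of dimension $m$, define
\[
\lambda(Z)=v\bigl(F_Z(\ell_0,\ldots,\ell_m)\bigr)\in[0,\infty],
\qquad \rho(Z)=\frac{\lambda(Z)}{\deg Z}.
\]
Let $\Omega$ be the completion of an algebraic closure of $K(\tau_{ij}:i\ge1)$, and let $O_\Omega$ be its valuation ring.

\begin{lemma}[Proximity]\label{lem:proximity}
Let $Z\subseteq\PP^n$ be a variety of degree $\sigma$. There are $\delta_1,\ldots,\delta_\sigma\in[0,\infty]$ with sum $\lambda(Z)$ and with the following properties.
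\begin{enumerate}
\item[(i)] Each positive $\delta_\nu$ equals $v(z-\gamma)$ for some point $z\in O_\Omega^n$ of $Z$.
\item[(ii)] If $Z$ is a node and $Z\cdot G_Z=\sum_W\iota_WW$, then
\[
v(b_Z)+\sum_W\iota_W\lambda(W)\ge\sum_\nu\min\{\delta_\nu,v(h_Z(\gamma))\}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Put $\ell=(\ell_1,\ldots,\ell_m)$. We first show that $v(F_Z(u_0,\ell))=0$. Work over the residue field of $O$, and specialize the $\tau_{ij}$ so that $\ell_i$ becomes
\[
u_i-\frac{u_i(1,\gamma)}{u_0(1,\gamma)}\,u_0\qquad(1\le i\le m).
\]
This is possible because these forms vanish at $(1,\gamma)$. By (C1), the reduction of $F_Z(u_0,\ell)$ specializes to the reduction of $F_Z$, which is nonzero.

Now apply (C2) over $\Omega$, and scale each vector $z_\nu$ to have valuation zero. Gauss's lemma gives $v(a)=0$. Substituting $u_0=\ell_0$, we obtain
\[
\lambda(Z)=\sum_\nu\delta_\nu,\qquad
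\delta_\nu=\min_{1\le j\le n}v(z_{\nu j}-\gamma_jz_{\nu0}).
\]
If $\delta_\nu>0$, then $z_{\nu0}$ is a unit, since otherwise every coordinate of $z_\nu$ would have positive valuation. Dividing by $z_{\nu0}$ proves (i).

The polynomial $h_Z$ has coefficients in $O$. Thus (i) gives
\[
v(G_Z(z_\nu))\ge\min\{\delta_\nu,v(h_Z(\gamma))\}
\]
when $\delta_\nu>0$, and the same inequality is clear when $\delta_\nu=0$. Renaming variables shows that $v(F_W(\ell))=\lambda(W)$. Taking valuations in (C3) proves (ii).
\end{proof}

Hensel's lemma produces a zero of the equations of an envelope. We must check that this zero lies on the correct component.

\begin{lemma}[Lifting]\label{lem:lifting}
Let $Y$, $g_1,\ldots,g_c$ and $\Delta$ form one of the chosen envelopes, and put $w=v(\Delta(\gamma))$. Suppose that $Y$ has a point $z\in O_\Omega^n$ with $2w<\delta:=v(z-\gamma)<\infty$. Then $Y$ has a point $\gamma^*\in O^n$ with $v(\gamma^*-\gamma)\ge\delta-w$.
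\end{lemma}

\begin{proof}
Write $x=(x',x'')$, where $x'$ consists of the $c$ variables used in $\Delta$. We have $v(g_i(\gamma))\ge\delta>2w$. Hensel's lemma gives a common zero $\gamma^*\in O^n$ of the $g_i$ with $(\gamma^*)''=\gamma''$ and $v(\gamma^*-\gamma)\ge\delta-w$. It is the only common zero $\zeta\in O_\Omega^n$ with $\zeta''=\gamma''$ and $v(\zeta-\gamma)>w$. So it suffices to find such a point $\zeta$ on $Y$.

Let $J$ be the matrix $\partial g/\partial x'$ evaluated at $z$, and put $\theta=\det J$. Then $v(\theta)=w$. Substitute $x=z+(\theta\xi,\theta^2y)$. By Taylor expansion,
\[
\theta^{-2}\adj(J)\,g=\xi+(\text{terms linear in }y)+(\text{terms of degree}\ge2),
\]
with all coefficients in $O_\Omega$. The formal implicit function theorem gives a solution $\xi=\phi(y)$ whose entries lie in $O_\Omega[[y]]$ and have no constant term.

Let $\mathfrak r$ be the kernel of the resulting homomorphism $R\to\Omega[[y]]$. It is a prime containing the $g_i$, and it is contained in the prime $\mathfrak z$ of polynomials vanishing at $z$. Since $\Delta\notin\mathfrak z$, the $g_i$ generate a prime of height $c$ in $R_{\mathfrak z}$. This prime must be $I(Y)R_{\mathfrak z}$. Hence $I(Y)\subseteq\mathfrak r$.

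Evaluate the series at $y=(\gamma''-z'')/\theta^2$, which has valuation at least $\delta-2w>0$. We obtain a point $\zeta$ of $Y$ with $\zeta''=\gamma''$ and $v(\zeta-\gamma)\ge\delta-w>w$, as required.
\end{proof}

\begin{proposition}\label{prop:descent}
Let $r,B\ge0$, and suppose that $v(b_Z)\le B$ for every node $Z$. If
\[
N:=\min_jv(f_j(\gamma))>(2D)^n(2r+4B),
\]
then $V$ has a point $\gamma^*\in O^n$ with $v(\gamma^*-\gamma)>r$.
\end{proposition}

\begin{proof}
Assume that there is no such point. In particular, $\gamma\notin V$, so $N$ is finite. Put $M=2r+4B$, and call a node $Z$ \emph{close} if
\[
\rho(Z)>(2D)^{\dim Z}M-2B.
\]
The root is close, because $\ell_0,\ldots,\ell_n$ have a common zero and so $\lambda(\PP^n)=\infty$. Choose a close node $Z$ of least dimension $m$, and let $\sigma$ be its degree. Note that $\rho(Z)>2r+2B$. We claim that
\begin{equation}\label{eq:step}
B+\sum_W\iota_W\lambda(W)\ge\min\{\lambda(Z)/2,\ N\}.
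\end{equation}

If $Z\not\subseteq V$, then $v(h_Z(\gamma))\ge N$. The claim follows from Lemma~\ref{lem:proximity}(ii), since $\sum_\nu\min\{\delta_\nu,N\}\ge\min\{\lambda(Z),N\}$.

Suppose that $Z\subseteq V$, and put $\delta=\max_\nu\delta_\nu$. Then $\delta\ge\rho(Z)>2r$. By Lemma~\ref{lem:proximity}(i), the variety $Z\subseteq Y_Z$ has a point $z$ with $v(z-\gamma)=\delta$. This number is finite because $\gamma\notin V$. If $v(h_Z(\gamma))<\delta/2$, Lemma~\ref{lem:lifting} gives a point $\gamma^*\in O^n$ of $Y_Z\subseteq V$ with $v(\gamma^*-\gamma)>\delta/2>r$. This is contrary to our assumption. Hence $v(h_Z(\gamma))\ge\delta/2\ge\delta_\nu/2$ for all $\nu$, and Lemma~\ref{lem:proximity}(ii) again gives \eqref{eq:step}.

If $m=0$, the sum in \eqref{eq:step} is empty, while both $\lambda(Z)/2$ and $N$ exceed $B$. Thus $m\ge1$. Since $\sum_W\iota_W\deg W=D\sigma$, it follows from \eqref{eq:step} and \eqref{eq:degree} that some $W$ satisfies
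\[
\rho(W)\ge\min\left\{\frac{\rho(Z)}{2D},\ \frac{N}{D^{n-m+1}}\right\}-\frac BD
>(2D)^{m-1}M-2B.
\]
The last expression is nonnegative. By Lemma~\ref{lem:proximity}(i), $W$ meets $\mathbb A^n$, so it is a child of $Z$. It is a close node of dimension $m-1$, a contradiction.
\end{proof}

\subsection{Heights}

Let $k=\QQ$, and suppose that the $f_j$ have integer coefficients of absolute value at most $H\ge2$. Scale every Chow form to have coprime integer coefficients.

For a complex polynomial $P$, let $\|P\|$ be the sum of the absolute values of its coefficients, and let $\mathrm M(P)$ be its Mahler measure. The measure is multiplicative, and it is at least $1$ on nonzero integer polynomials. It is at most the maximum of $|P|$ on the unit torus, and hence at most $\|P\|$. Conversely, $\|P\|\le2^{\Sigma}\,\mathrm M(P)$, where $\Sigma$ is the sum of the partial degrees. Each coefficient of a linear form is bounded in absolute value by its measure. See \cite[Section~1.6]{BG}.

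\begin{proposition}\label{prop:heights}
The envelopes in the tree can be chosen with integer equations so that every $b_Z$ is a nonzero integer and
\[
\log|b_Z|\le(2D)^{O(n^2)}\log H.
\]
\end{proposition}

\begin{proof}
Let $Z$ be a node of degree $\sigma\le D^n$. Put $F=F_Z$ and $L=\log H+\log\|F\|$. We bound first $h_Z$, and then $b_Z$ and the children of $Z$.

\smallskip\noindent\textbf{The polynomial $h_Z$.}
Fix $1\le E\le D$ and use the notation of Lemma~\ref{lem:gradient}. For a monomial $g$, we have $\|P_g\|\le(\sigma\|F\|)^E$. Pseudo-division of $P_g$ by $F$ in the variable $u_{00}$ takes a fixed number of steps, at most $E\sigma$. Each step is linear in $g$ and multiplies the norm by at most $2\|F\|$.

By Lemma~\ref{lem:gradient}, $I(Z)_{\le E}$ is therefore the kernel of an integer matrix with at most $(2D)^n$ columns. Its entries have absolute value at most
\[
(\sigma\|F\|)^E(2\|F\|)^{E\sigma}.
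\]
Cramer's rule gives a spanning set of integer polynomials $g$ with $\log\|g\|\le(2D)^{O(n)}L$.

If $Z\subseteq V$, select the equations of the envelope from such a set. Its minor satisfies $\|\Delta\|\le c!\prod_i(D\|g_i\|)$. If $Z\not\subseteq V$, then $\|h_Z\|\le(d+1)^nH$. In both cases,
\begin{equation}\label{eq:h-height}
\log\|h_Z\|\le(2D)^{O(n)}L.
\end{equation}

\smallskip\noindent\textbf{The constant and the children.}
Apply (C2) and (C3) to generic $\ell$, using the Gauss extension of any $p$-adic valuation. Scale the $z_\nu$ to have valuation zero. Then $a$ and the $F_W(\ell)$ have valuation zero, so $v_p(b_Z)\ge0$. Hence $b_Z$ is an integer.

Next let $\ell$ be complex, with all coefficients on the unit circle and with $F(u_0,\ell)\ne0$. Such $\ell$ are dense in the unit torus. Writing $|z_\nu|$ for the maximum norm, we have
\[
|a|\prod_\nu|z_\nu|\le\mathrm M\bigl(F(u_0,\ell)\bigr)\le\|F\|.
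\]
Thus the left side of (C3) has absolute value at most $\|h_Z\|^\sigma\|F\|^D$. It follows that
\[
|b_Z|\prod_W\mathrm M(F_W)^{\iota_W}\le\|h_Z\|^\sigma\|F\|^D.
\]
Every factor on the left is at least $1$. Each $F_W$ has at most $n(n+1)$ variables, and its partial degrees are at most $D\sigma$. With \eqref{eq:h-height}, this gives
\[
\log|b_Z|\le(2D)^{O(n)}L,\qquad
\log\|F_W\|\le(2D)^{O(n)}L.
\]
At the root, $F$ is a determinant and $\|F\|=(n+1)!$. The tree has $n+1$ levels, so induction proves the assertion.
\end{proof}

\subsection{Proof of the main results}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take $K=k((t))$. All the polynomials in the construction have coefficients in $k$, and $v(b_Z)=0$ for every node. Proposition~\ref{prop:descent}, with $B=0$, gives the upper bound.

For the lower bound, let
\[
I=(x_1-x_2^d,\ \ldots,\ x_{n-1}-x_n^d,\ x_1^d).
\]
Its only zero is the origin. The tuple with entries $\gamma_i=t^{rd^{n-i}}$ has order $r$. It satisfies the first $n-1$ equations exactly, and the last one to order $d^nr$. Hence $\beta_I(r)\ge d^nr$.
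\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:t}]
Apply Theorem~\ref{thm:main} in $n+1$ variables to the tuple $(t,\gamma)$. We obtain an exact solution $(\theta,\eta)$ congruent to $(t,\gamma)$ modulo $t^{r+1}$. Since $r\ge1$, the substitution $t\mapsto\theta$ defines a $k$-automorphism $\psi$ of $k[[t]]$. It is the identity modulo $t^{r+1}$. Take $\gamma^*=\psi^{-1}(\eta)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:padic}]
Choose the tree as in Proposition~\ref{prop:heights}. It does not depend on $p$. Put
\[
A_0=\prod_Z|b_Z|,\qquad A=A_0^{4(2D)^n}.
\]
There are at most $nD^n+1$ nodes, so $\log A\le(2D)^{O(n^2)}\log H$. For a given prime $p$, apply Proposition~\ref{prop:descent} with $K=\QQ_p$ and $B=v_p(A_0)$. Its threshold is
\[
(2D)^n(2r+4B)=2(2D)^nr+v_p(A).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:finite}]
We use two published results. First, polynomials over a finite field, in dense representation, can be factored in expected time polynomial in their size and in $\log q$ \cite{GK,Len}. Second, let $Y$ be a geometrically irreducible affine variety over $\FF_q$, of dimension $m\ge1$ and degree $\sigma$. If $q>2(m+1)\sigma^2$, then
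\[
\bigl|\#Y(\FF_q)-q^m\bigr|\le(\sigma-1)(\sigma-2)q^{m-1/2}+5\sigma^{13/3}q^{m-1}
\]
by \cite[Theorem~7.1]{CM}.

If $q\le100(n+1)D^{5n}$, test all $q^n$ points. Assume that $q$ is larger. Then every geometrically irreducible envelope $Y_Z$ has a rational point. This follows from the estimate in positive dimension and is clear in dimension zero. Conversely, a rational point of $V$ is a smooth point of some $Y_Z$, by Corollary~\ref{cor:cover}. It lies on all the conjugate geometric components of $Y_Z$, so there is only one. Hence $V(\FF_q)\ne\emptyset$ if and only if some $Y_Z$ is geometrically irreducible.

It remains to construct the tree and test its envelopes. Represent each variety by its Chow form. All polynomials below have at most $(n+1)^2$ variables and degree at most $(2D)^{O(n)}$. Their dense size is thus $(2D)^{O(n^3)}$. The following operations take expected time polynomial in this size, in $s$ and in $\log q$.

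\smallskip\noindent\textbf{Equations and inclusions.}
Lemma~\ref{lem:gradient} tests whether a polynomial vanishes on $Z$, and computes $I(Z)_{\le E}$ by linear algebra. A variety $Y$ is the zero set of $I(Y)_{\le\deg Y}$ \cite[Proposition~3]{Hei}. So we can also test whether $Z\subseteq Y$.

\smallskip\noindent\textbf{Hypersurface sections.}
Compute the right side of \eqref{eq:resultant} and factor it. The irreducible factors are the Chow forms of the components. A component lies at infinity exactly when its Chow form does not involve the coefficients of $x_0$.

\smallskip\noindent\textbf{Envelopes.}
For each $e\le D$, compute a basis of $I(Z)_{\le e}$. By successively bordering minors, find its Jacobian rank $c$ on $Z$, together with basis elements $g_1,\ldots,g_c$ and a minor $\Delta$ that realize this rank. Discard $e$ unless $c\ge1$ and $ce\le D$.

The $g_i$ are part of a regular system of parameters at the generic point of $Z$. Starting from $\PP^n$, cut successively by $g_1,\ldots,g_c$, each time keeping the unique component that contains $Z$. Accept the resulting variety $Y$ if every $f_j$ vanishes on it. An accepted variety is an envelope. For the value of $e$ in Theorem~\ref{thm:envelope}, the procedure gives $Y=V(\fq)$, which is accepted.

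\smallskip\noindent\textbf{Geometric irreducibility.}
The number of geometric components of $Y$ divides $\deg Y$. Thus $Y$ is geometrically irreducible exactly when $F_Y$ remains irreducible over the extension of $\FF_q$ of degree $\deg Y$. This is tested by factoring.

\smallskip
There are at most $nD^n+1$ nodes, and each requires $s(2D)^{O(n)}$ such operations. This gives the stated running time.
\end{proof}

\end{document}
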